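\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}

\newcommand{\e}{\mathrm{e}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\L}{\mathrm{L}}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\Div}{div}
\allowdisplaybreaks

\begin{document}

\title[Non-uniqueness and instability for small plane flows]{Non-uniqueness and instability for small Navier--Stokes flows in plane exterior domains}
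\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every smooth exterior domain of the plane, the steady Navier--Stokes equations are shown to have two different small solutions for certain arbitrarily small smooth data without flux. They also have arbitrarily small solutions of order $1/|x|$ which are unstable. Both results come from a resonance in a bilinear feedback system whose time variable is the logarithm of the radius. We further prove that the flow around a slowly rotating disc with weak injection can be unstable, which answers a question of Higaki.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with uniqueness and stability of small solutions of the steady Navier--Stokes system
\begin{equation}\label{eq:NS}
\left\{
\begin{aligned}
-\Delta u+(u\cdot\nabla)u+\nabla p&=f &&\text{in }\Omega,\\
\Div u&=0 &&\text{in }\Omega,\\
u&=a &&\text{on }\partial\Omega,\\
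u(x)&\to\lambda\ee_1 &&\text{as }|x|\to\infty,
\end{aligned}
\right.
\end{equation}
where $\Omega\subset\R^2$ is any exterior domain with smooth boundary. We show that neither property follows from smallness. For every small $\alpha>0$ we find smooth data $(a,f)$ of size $O(\alpha)$ and a speed $\lambda\in[\e^{-4\pi/\alpha},\e^{-2\pi/\alpha}]$ for which \eqref{eq:NS} has two different solutions with
\[
\|u\|_{\L^\infty(\Omega)}+\|\nabla u\|_{\L^2(\Omega)}\le C\alpha
\]
(Theorem~\ref{thm:nonunique}). For $\lambda=0$ we find a solution with $|u(x)|\le C\alpha/|x|$ which is linearly and nonlinearly unstable in $\L^2(\Omega)$ (Theorem~\ref{thm:unstable}). In both results one may require that $f=0$ and that $a$ has zero flux. Alternatively, one may require that $a=0$ and that $f$ is supported in a fixed compact set.

In bounded domains and in three-dimensional exterior domains, small steady flows are unique and stable, see \cite{BM,Galdi,Heywood}. The proofs use the Poincar\'e or the Hardy inequality. Outside a plane obstacle the Hardy inequality holds only with a logarithmic loss, and both questions have remained open.

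The uniqueness problem is discussed in \cite[Section~XII.2]{Galdi} and \cite[Section~5]{Russo}. Finn and Smith \cite{FS} constructed solutions for small $\lambda\ne0$. For $a=0$ and $f=0$, Korobkov and Ren \cite{KR} proved that these are the only solutions with finite Dirichlet integral. Uniqueness is also known in the whole plane for forces which are small in relation to $\lambda$ \cite{GKR}, and for certain potential flows without circulation \cite{Russo}. The classical counterexample of Hamel \cite{Hamel} needs a flux below $-2\pi$, so it is not small. Fujii \cite{Fujii} has recently obtained non-uniqueness in the whole plane for small forces in $\dot H^{-2}$ and solutions in $\L^2$. Our examples, in contrast, are classical solutions with finite Dirichlet integral, and the data are small in every $C^k$-norm.

For stability, the energy method applies if $\sup|x|\log(\e+|x|)|u(x)|$ is small. This excludes the scale-invariant decay $1/|x|$, which is that of the flow around a rotating cylinder. Small flows with this decay are known to be stable under symmetric perturbations \cite{GY,Guillod}. Without symmetry, stability has been proved for the radial source or sink \cite{Guillod}, for the rotating flow outside a disc \cite{Mae} and certain perturbations of it \cite{Hig19}, and for the rotating disc with suction \cite{Hig23}. The case of injection is posed as an open problem in \cite[Remark~1.2(iii)]{Hig23}. Theorem~\ref{thm:unstable} shows that there is no general stability theorem in this class, and Theorem~\ref{thm:injection} answers the question on injection in the negative.

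Our approach resembles that of Hosfeld, Jacob, Schwenninger and Tucsnak \cite{HJST}, who build on \cite{TW}. They treat a quadratic term as the input of a well-posed linear system and close the loop by a contraction in an exponentially weighted norm. In our setting $\log|x|$ plays the role of time, so that the weight is a power of $|x|$. As the linear system we take the one in which the force on the obstacle is an input and its translation velocity is an output. This is the mobility formulation of Stokes flow, and the corresponding loop has gain $O(\alpha)$. The no-slip condition then asks for a zero of the output. Over a logarithmic distance $4\pi/\alpha$, a vortex of strength $\alpha$ turns the output through a full revolution. For the disc, this is the near resonance which appears in the explicit computations of Maekawa \cite{Mae} and Higaki \cite{Hig19}. Our main observation is that a weak straining flow, carried by the vortex, turns at exactly the rate needed to reverse the orientation of the input-output map. A zero then exists for topological reasons, whatever the shape of the obstacle.

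The paper is organized as follows. Section~\ref{sec:feedback} contains the feedback system and the resonance theorem. In Section~\ref{sec:flow} we construct an exact steady flow consisting of a vortex and a weak strain. Section~\ref{sec:applications} applies these results to the steady problem and to the evolution problem, and treats the rotating disc.

\subsection*{Notation}
We write $B_r$ for the open disc of radius $r$ about the origin, $(r,\theta)$ for polar coordinates, $\ee_r,\ee_\theta$ for the polar frame, and $\nabla^\perp=(-\partial_2,\partial_1)$. We set $v\odot w=v\otimes w+w\otimes v$ and $(\Div T)_j=\sum_k\partial_kT_{jk}$. The norm of $\L^q$ is $\|\cdot\|_q$. The weak space $\L^{q,\infty}$, $1<q<\infty$, carries the norm $\sup_A|A|^{1/q-1}\int_A|g|$. Bessel functions of the third kind with imaginary argument (Macdonald functions) are denoted by $K_\nu$. Constants $C,c>0$, including those in $O(\cdot)$, are independent of $\alpha$ and $\lambda$.

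\section{Resonance for bilinear feedback systems in exterior domains}\label{sec:feedback}

We work under the following standing assumptions.
\begin{itemize}
\item $\Omega=\R^2\setminus\overline\Ob$ is connected, where $\Ob$ is a bounded open set with smooth boundary, $\overline{B_2}\subset\Ob$ and $\overline\Ob\subset B_R$. The inclusions can always be arranged by a translation and the scaling of \eqref{eq:NS}.
\item $L$ is either $L_O=-\Delta+\partial_1$ or $L_B=-\Delta+1$.
\item $0<\lambda\le\lambda_0$, where $\lambda_0\le 1/(4R)$ is small and depends only on $\Omega$.
\end{itemize}
In this section lengths are measured in units of $1/\lambda$, so the obstacle is $\lambda\Ob$.

All loops will be closed by the following standard form of the contraction argument used in \cite[Section~2]{HJST}.

\begin{lemma}\label{lem:loop}
Let $Z$ be a Banach space, let $\Lambda\colon Z\to Z$ be linear with $\|\Lambda\|\le\frac14$, and let $N\colon Z\times Z\to Z$ be bilinear with $\|N(z,y)\|\le k\|z\|\|y\|$, $k>0$. If $\|z_0\|\le\frac1{16k}$, then
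\[
z=z_0+\Lambda z+N(z,z)
\]
has exactly one solution with $\|z\|\le\frac1{8k}$. It satisfies $\|z\|\le2\|z_0\|$ and $\|z-(I-\Lambda)^{-1}z_0\|\le6k\|z_0\|^2$.
\end{lemma}

\begin{proof}
The right-hand side has Lipschitz constant $\frac12$ on the closed ball of radius $\frac1{8k}$ and maps the closed ball of radius $2\|z_0\|$ into itself. The last estimate follows from $\|(I-\Lambda)^{-1}\|\le\frac43$.
\end{proof}

Let $E$ be the fundamental tensor of $Lv+\nabla q=g$, $\Div v=0$ in $\R^2$, and let
\[
E_0(x)=\frac1{4\pi}\Big(-\log|x|\,I+\frac{x\otimes x}{|x|^2}\Big)
\]
be that of the Stokes system. Put $\Theta=\Gamma+\frac1{2\pi}\log|x|$, where $\Gamma$ is the scalar fundamental solution of $L$. For $L_O$ we have
\[
\Gamma=\tfrac1{2\pi}\e^{x_1/2}K_0(|x|/2),\qquad
E=\begin{pmatrix}\Gamma-\partial_1\Theta&-\partial_2\Theta\\-\partial_2\Theta&\partial_1\Theta\end{pmatrix},
\]
cf.\ \cite[Section~VII.3]{Galdi}. For $L_B$ we have $\Gamma=\frac1{2\pi}K_0(|x|)$ and $E=\Gamma I-\nabla^2\Theta$. In both cases the expansions of $K_0$ at zero and at infinity give, for $j=1,2$,
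\begin{align}
|E-E_0|&\le C,&|\nabla^j(E-E_0)|&\le C|x|^{1/2-j}&&\text{if }0<|x|\le4,\label{eq:near}\\
|E|&\le C\varpi,&|\nabla^jE|&\le C\varpi^2&&\text{if }|x|\ge\tfrac12,\label{eq:far}
\end{align}
where $\varpi=|x|^{-1/2}\e^{-(|x|-x_1)/8}+|x|^{-1}$ belongs to $\L^{3,\infty}(\R^2\setminus B_{1/2})$. In particular,
\begin{equation}\label{eq:global}
E\in\L^{3,\infty}(\R^2),\qquad \nabla E\in\L^{3/2,\infty}(\R^2)\cap\L^{5/3}(\R^2),\qquad|\nabla E(x)|\le C/|x|.
\end{equation}
For a tensor field $T$ we set $(\K T)_i=-\sum_{j,k}\partial_kE_{ij}*T_{jk}$. Then $v=\K T$ is solenoidal and solves $Lv+\nabla q=-\Div T$.

Next we introduce the weight $\rho(x)=\min\{1,\max\{\lambda,|x|\}\}$ and the norms
\[
\|g\|_{\sigma,q}=\|\rho^\sigma g\|_\infty+\|\one_{\{|x|>1\}}g\|_{\L^{q,\infty}},\qquad\sigma\ge0.
\]
They are non-increasing in $\sigma$ and satisfy
\begin{equation}\label{eq:holder}
\|v\otimes w\|_{\sigma+\sigma',3/2}\le C\|v\|_{\sigma,3}\|w\|_{\sigma',3}.
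\end{equation}
The \emph{state space} $X$ consists of the vector fields on $\R^2$ with finite norm $\|\cdot\|_X=\|\cdot\|_{1/2,3}$. The \emph{input space} $Y$ consists of the symmetric tensor fields with finite norm $\|\cdot\|_Y=\|\cdot\|_{3/2,3/2}$. As sets, $X$ and $Y$ do not depend on $\lambda$, and their norms are uniformly equivalent for $\lambda$ in a compact subset of $(0,\lambda_0]$. For $T\in Y$ and $\lambda\le r\le1$ let
\[
(\J T)(r)=\int_{r<|y|<1}\frac{T_{\theta\theta}(y)-T_{rr}(y)}{4\pi|y|}\,\ee_r(y)\d y .
\]

\begin{lemma}\label{lem:plane}
For $T\in Y$ we have $\|\K T\|_X\le C\|T\|_Y$, $\|\nabla\K T\|_2\le C\lambda^{-1/2}\|T\|_Y$ and
\begin{equation}\label{eq:volterra}
|\K T(x)-(\J T)(\rho(x))|\le C\|T\|_{1,3/2},\qquad x\in\R^2.
\end{equation}
If $(T_n)$ is bounded in $Y$, then $(\K T_n)$ is equicontinuous. If moreover $T_n\to T$ almost everywhere, then $\K T_n\to\K T$ locally uniformly.
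\end{lemma}

\begin{proof}
Write $T=T'+T''$ with $T'=\one_{B_1}T$. We use \eqref{eq:global}, H\"older's inequality with exponents $\frac53,\frac52$, and O'Neil's inequality $\L^{3/2,\infty}*\L^{3/2,\infty}\subset\L^{3,\infty}$ \cite{ONeil}. They give
\[
\|\K T''\|_\infty+\|\K T''\|_{\L^{3,\infty}}\le C\|T\|_Y\le C\|T\|_{1,3/2}.
\]
Furthermore,
\[
|\K T'(x)|\le C\|T\|_Y\int_{B_1}\frac{\d y}{|x-y|\,\rho(y)^{3/2}}\le\frac{C\|T\|_Y}{\rho(x)^{1/2}(1+|x|)} .
\]
This proves the first estimate. The Fourier multiplier of $\nabla\K$ is bounded and $\|T\|_2\le C\lambda^{-1/2}\|T\|_Y$, which proves the second.

It suffices to prove \eqref{eq:volterra} for $T'$, and we may assume $|T'|\le1/\rho$. We have
\[
\int_{|y|<2\rho(x)}\frac{\d y}{|x-y|\max\{\lambda,|y|\}}\le C,
\]
as one sees by treating $|x|\le\lambda$ and $|x|>\lambda$ separately and rescaling. So the region $|y|<2\rho(x)$ contributes $O(1)$ to $\K T'(x)$, and it clearly does so to $(\J T)(\rho(x))$. In the region $2\rho(x)<|y|<1$ we have $|x|\le\rho(x)<|y|/2$. By \eqref{eq:near} and the oddness of $\nabla E_0$,
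\[
-\nabla E(x-y)=\nabla E_0(y)+O\big(\rho(x)|y|^{-2}+|y|^{-1/2}\big).
\]
The error, integrated against $1/|y|$, is $O(1)$. With $n=y/|y|$ we have
\[
4\pi|y|\,\partial_k(E_0)_{ij}(y)=-\delta_{ij}n_k+\delta_{ik}n_j+\delta_{jk}n_i-2n_in_jn_k.
\]
Contracting with the symmetric tensor $T_{jk}$ gives $(T_{\theta\theta}-T_{rr})n_i$, and \eqref{eq:volterra} follows.

Finally, a bounded sequence in $Y$ is bounded in $\L^{5/2}$, and it converges weakly there if it converges almost everywhere. Since $\nabla E\in\L^{5/3}$, the last assertions follow.
\end{proof}

We now add the obstacle. The next lemma states that the open loop system is well-posed, uniformly in $\lambda$. Its inputs are a force $F\in\R^2$ and a stress $T$, and its output is the velocity $v(0)$ of the obstacle.

\begin{lemma}\label{lem:open}
There are linear maps $S_\lambda\colon\R^2\times Y\to X$ such that $v=S_\lambda(F,T)$ has the following properties.
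\begin{enumerate}[label=(\roman*)]
\item $v$ is continuous, solenoidal, constant on $\lambda\Ob$, and $Lv+\nabla q=-\Div T$ in $\lambda\Omega$ for some $q$. If $L=L_B$, then $v\in\L^2(\R^2)$.
\item $\|v\|_X+\lambda^{1/2}\|\nabla v\|_2\le C(|F|+\|T\|_Y)$.
\item For all $x\in\R^2$,
\[
\Big|v(x)-\frac F{4\pi}\log\frac1{\rho(x)}-(\J T)(\rho(x))\Big|\le C(|F|+\|T\|_{1,3/2}).
\]
\item If $\lambda_n\to\lambda$, $F_n\to F$ and $(T_n)$ is bounded in $Y$, then the functions $S_{\lambda_n}(F_n,T_n)$ are equicontinuous. If moreover $T_n\to T$ almost everywhere, they converge to $S_\lambda(F,T)$ locally uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a Stokes corrector.} Let $B=B_R$. Let $\V$ be the space of solenoidal fields in $W^{1,4}(B)$ modulo constants, with norm $\|\nabla z\|_{\L^4(B)}$. Tensors in $\L^4(B)$ are extended by zero, and $\K_0$ is defined like $\K$ with $E_0$ in place of $E$. We claim that there is a bounded linear map $\G\colon\V\to\L^4(B)^{2\times2}$ such that
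\begin{equation}\label{eq:corrector}
\Div\G z=0\ \text{ in }\Omega,\qquad z+\K_0\G z\ \text{ is constant on }\Ob.
\end{equation}

Take the representative $z$ with mean zero. By the classical theory of the Stokes system \cite[Chapters~IV and~V]{Galdi}, the problem
\[
-\Delta h+\nabla q=0,\quad\Div h=0\ \text{ in }\Omega,\qquad h=-z\ \text{ on }\partial\Omega
\]
has exactly one solution with $\nabla h,q\in\L^2(\Omega)$. No limit is prescribed at infinity. This solution satisfies $|\nabla h|+|q|=O(|x|^{-2})$ and
\[
\|h\|_{W^{1,4}(\Omega\cap B)}+\|q\|_{\L^4(\Omega\cap B)}\le C\|z\|_{W^{1,4}(B)}.
\]
Set $h=-z$ and $q=0$ in $\Ob$, and let $\Sigma=\nabla h-qI$. Then $\Div\Sigma=0$ in $\Omega$. Fix $\chi\in C_c^\infty(B)$ with $\chi=1$ near $\overline\Ob$. The field $\Sigma\nabla\chi=-\Div((1-\chi)\Sigma)$ has integral zero because $\Sigma=O(|x|^{-2})$. Bogovski\u\i's operator \cite[Section~III.3]{Galdi} therefore gives $\Sigma'\in W_0^{1,4}(B)$ with $\Div\Sigma'=\Sigma\nabla\chi$. Put $\G z=\chi\Sigma-\Sigma'$. Then $\Div\G z=\Div\Sigma$ in $\R^2$. Hence $h$ and $\K_0\G z$ solve the same Stokes system in $\R^2$. Both have gradients in $\L^2$, so they differ by a constant. This proves \eqref{eq:corrector}.

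\emph{Step 2: definition of $S_\lambda$.} Let $\K_\lambda$ be defined like $\K$ with the kernel $\lambda(\nabla E)(\lambda\,\cdot)$. By \eqref{eq:near}, the gradient of the kernel of $\K_\lambda-\K_0$ is bounded by $C\lambda^{1/2}|x|^{-3/2}$ on $B_{2R}$. Thus $D_\lambda=(\K_\lambda-\K_0)\G$ is an operator on $\V$ which is norm continuous in $\lambda$, and $\|D_\lambda\|\le C\lambda^{1/2}\le\frac12$ if $\lambda_0$ is small. With $\delta_\lambda=\one_{B_\lambda}/(\pi\lambda^2)$ we define
\begin{gather*}
w=(E*\delta_\lambda)F+\K T,\qquad z=w(\lambda\,\cdot)|_B,\qquad z'=(I-D_\lambda)^{-1}z,\\
G=\G z',\qquad S_\lambda(F,T)=w+(\K_\lambda G)(\cdot/\lambda).
\end{gather*}
That $z\in\V$ is checked in Step~3. We have $z+\K_\lambda G=z'+\K_0\G z'$ in $\V$, so $v=S_\lambda(F,T)$ is constant on $\lambda\Ob$. Moreover,
\[
v=(E*\delta_\lambda)F+\K(T+\widetilde G),\qquad\widetilde G=\lambda^{-1}G(\cdot/\lambda),
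\]
and $\delta_\lambda$ and $\Div\widetilde G$ vanish in $\lambda\Omega$. For $L_B$ the Fourier transforms of $E$ and $\nabla E$ are bounded, so that $v\in\L^2$. This proves (i).

\emph{Step 3: estimates.} By \eqref{eq:near}--\eqref{eq:global},
\begin{gather*}
\Big|E*\delta_\lambda-\frac{I}{4\pi}\log\frac1\rho\Big|\le C,\qquad\|E*\delta_\lambda\|_X\le C,\\
\|\nabla E*\delta_\lambda\|_\infty\le C\lambda^{-1},\qquad\|\nabla E*\delta_\lambda\|_2\le C\|\delta_\lambda\|_{10/9}\le C\lambda^{-1/2}.
\end{gather*}
Let $\sigma\in\{1,\frac32\}$ and $T_1=\one_{B_{2\lambda R}}T$. The Calder\'on--Zygmund inequality for $E_0$ and Young's inequality for $E-E_0$ give
\[
\|\nabla\K T_1\|_{\L^4(B_{\lambda R})}\le C\|T_1\|_4\le C\lambda^{1/2-\sigma}\|T\|_{\sigma,3/2}.
\]
The bounds on $\nabla^2E$ give $|\nabla\K(T-T_1)|\le C\lambda^{-\sigma}\|T\|_{\sigma,3/2}$ on $B_{\lambda R}$. Since $\|z\|_\V=\lambda^{1/2}\|\nabla w\|_{\L^4(B_{\lambda R})}$, we obtain
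\[
\|G\|_4\le C\|z\|_\V\le C\big(|F|+\lambda^{1-\sigma}\|T\|_{\sigma,3/2}\big).
\]
By \eqref{eq:global}, H\"older's inequality and Plancherel's theorem,
\[
|\K\widetilde G(x)|\le\frac{C\lambda\|G\|_4}{\max\{\lambda,|x|\}},\qquad\|\nabla\K\widetilde G\|_2\le C\|G\|_4 .
\]
Together with Lemma~\ref{lem:plane}, the choice $\sigma=\frac32$ yields (ii), and $\sigma=1$ yields (iii).

\emph{Step 4: continuity.} The assertions in (iv) hold for $w_n$ by Lemma~\ref{lem:plane}. The sequences $(z_n)$ and $(G_n)$ are bounded in $\V$ and $\L^4(B)$. If $T_n\to T$ almost everywhere, then $z_n\to z$ uniformly, hence weakly in $\V$, and so $G_n\to G$ weakly in $\L^4(B)$. The kernel of $\K_\lambda$ depends continuously on $\lambda$ in $\L^{5/3}$. Hence the assertions also hold for $(\K_{\lambda_n}G_n)(\cdot/\lambda_n)$.
\end{proof}

We close the loop by the feedback $T=W_\lambda\odot v+\vartheta\,v\otimes v$, where $\vartheta\in\{0,1\}$ and $W_\lambda$ is a given flow. Let
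\[
I_\alpha=[\e^{-4\pi/\alpha},\e^{-2\pi/\alpha}].
\]

\begin{assumption}\label{ass}
The vector fields $W_\lambda$, $\lambda\in I_\alpha$, satisfy $\|W_\lambda\|_{1,3}\le M\alpha$, and $W_{\lambda_n}\to W_\lambda$ almost everywhere whenever $\lambda_n\to\lambda$. Moreover, for $2R\lambda<r<1$ and $t=\frac\alpha2\log\frac r\lambda$,
\begin{equation}\label{eq:profile}
\big|rW_\lambda-\alpha\ee_\theta-2\alpha^{7/4}\cos(2\theta-t)\ee_r\big|\le M\alpha(\alpha+r^{1/2}).
\end{equation}
\end{assumption}

\begin{theorem}\label{thm:resonance}
For every $M\ge1$ there is $\alpha_0>0$ with the following property. Let $0<\alpha<\alpha_0$, let Assumption~\ref{ass} hold, and let $\vartheta\in\{0,1\}$ and $\varepsilon>0$. Then there are $\lambda\in I_\alpha$ and a continuous solenoidal field $v\in X\setminus\{0\}$ such that $\|v\|_\infty+\|\nabla v\|_2\le\varepsilon$ and
\begin{equation}\label{eq:closed}
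\left\{
\begin{aligned}
Lv+\Div(W_\lambda\odot v+\vartheta\,v\otimes v)+\nabla q&=0&&\text{in }\lambda\Omega,\\
v&=0&&\text{on }\lambda\overline\Ob.
\end{aligned}
\right.
\end{equation}
If $L=L_B$, then $v\in\L^2(\R^2)$.
\end{theorem}

\begin{proof}
Constants may depend on $M$ in this proof.

\emph{Step 1: closing the loop.} By \eqref{eq:holder},
\[
\|W_\lambda\odot v\|_Y\le C\alpha\|v\|_X,\qquad\|v\odot w\|_Y\le C\|v\|_X\|w\|_X.
\]
So Lemmas~\ref{lem:loop} and~\ref{lem:open} give $\delta_0>0$ such that, for small $\alpha$ and $|F|\le\delta_0$, the equation
\begin{equation}\label{eq:fixed}
v=S_\lambda(F,W_\lambda\odot v+\vartheta\,v\otimes v)
\end{equation}
has a solution $v_{\lambda,F}$ with $\|v_{\lambda,F}\|_X\le C|F|$. It is unique in a closed ball whose radius is independent of $\lambda$ and $F$. If $v^0_{\lambda,F}$ denotes the solution for $\vartheta=0$, then
\begin{equation}\label{eq:quadratic}
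|v_{\lambda,F}(0)-v^0_{\lambda,F}(0)|\le C\lambda^{-1/2}|F|^2.
\end{equation}

The output $v_{\lambda,F}(0)$ is continuous in $(\lambda,F)$. Indeed, let $(\lambda_n,F_n)\to(\lambda,F)$. By Lemma~\ref{lem:open}(iv), every subsequence of $v_{\lambda_n,F_n}$ has a subsequence which converges locally uniformly. By Fatou's lemma the limit lies in the ball of uniqueness. By (iv) again it solves \eqref{eq:fixed}, so it equals $v_{\lambda,F}$.

\emph{Step 2: reduction to an ordinary differential equation.} Let $v=v^0_{\lambda,F}$ and $T=W_\lambda\odot v$. We identify $\R^2$ with $\C$ and put
\[
b=\frac F{2\pi\alpha},\qquad\kappa=\alpha^{3/4},\qquad\tau=\frac\alpha2\log\frac1\lambda\in[\pi,2\pi].
\]
For $t\in[0,\tau]$ let $r(t)=\lambda\e^{2t/\alpha}$ and
\[
y(t)=\frac F{4\pi}\log\frac1{r(t)}+(\J T)(r(t)).
\]
The quantity $m=|F|+\alpha\|v\|_\infty$ is finite, and $\|T\|_{1,3/2}\le C\alpha\|v\|_{0,3}\le Cm$ by \eqref{eq:holder}. Lemma~\ref{lem:open}(iii) shows that
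\begin{equation}\label{eq:vy}
|v(x)-y(t)|\le Cm\qquad\text{if }\rho(x)=r(t).
\end{equation}
Let $\langle\cdot\rangle_s$ be the mean over the circle of radius $r(s)$, and let $W_r,W_\theta$ be the polar components of $W_\lambda$. The definition of $y$ reads
\[
y(t)=(\tau-t)b+\frac2\alpha\int_t^\tau\big\langle r(W_\theta v_\theta-W_rv_r)\ee_r\big\rangle_s\d s .
\]
We make two replacements in the integral. First, we replace $v$ by the constant $y(s)$. Since $r|W_\lambda|\le M\alpha$, the error is $O(m)$. Second, we replace $rW_\lambda$ by the profile in \eqref{eq:profile}. Here the error is $O(\alpha\|y\|_\infty)$, because $\int_0^\tau r(s)^{1/2}\d s\le\alpha$ and because $r(s)\le2R\lambda$ only on an interval of length $O(\alpha)$. For a constant vector $y$ one has
\[
\big\langle(y\cdot\ee_\theta)\ee_r\big\rangle_s=-\tfrac\iu2y,\qquad
\big\langle\cos(2\theta-s)(y\cdot\ee_r)\ee_r\big\rangle_s=\tfrac14\e^{\iu s}\bar y .
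\]
Therefore
\begin{equation}\label{eq:integral}
y(t)=(\tau-t)b-\int_t^\tau\big(\iu y(s)+\kappa\e^{\iu s}\bar y(s)\big)\d s+O(m+\alpha\|y\|_\infty).
\end{equation}

For small $\alpha$, Gronwall's inequality gives $\|y\|_\infty\le C(|b|+m)$. By \eqref{eq:vy}, $\|v\|_\infty\le C|b|+C\alpha\|v\|_\infty$. Hence $\|v\|_\infty+\|y\|_\infty\le C|b|$ and $m\le C\alpha|b|$, so the error in \eqref{eq:integral} is $O(\alpha|b|)$. Let $y_*$ solve
\begin{equation}\label{eq:ode}
\dot y_*=\iu y_*+\kappa\e^{\iu t}\bar y_*-b,\qquad y_*(\tau)=0.
\end{equation}
Gronwall's inequality, applied to $y-y_*$, and \eqref{eq:vy} give
\begin{equation}\label{eq:output}
v^0_{\lambda,F}(0)=y_*(0)+O(\alpha|b|).
\end{equation}

\emph{Step 3: the endpoints of $I_\alpha$.} The function $d=\e^{-\iu t}y_*$ satisfies
\[
d(t)=\int_t^\tau\e^{-\iu s}\big(b-\kappa\bar d(s)\big)\d s=\iu b(\e^{-\iu\tau}-\e^{-\iu t})+O(\kappa|b|).
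\]
For $\tau=\pi$ this gives $d(0)=-2\iu b+O(\kappa|b|)$. For $\tau=2\pi$ we insert the approximation into the integral and get
\[
d(0)=\iu\kappa\bar b\int_0^{2\pi}\e^{-\iu s}(1-\e^{\iu s})\d s+O(\kappa^2|b|)=-2\pi\iu\kappa\bar b+O(\kappa^2|b|).
\]
By \eqref{eq:output},
\begin{equation}\label{eq:ends}
v^0_{\lambda,F}(0)=
\begin{cases}
-2\iu\big(b+O(\alpha^{3/4}|b|)\big)&\text{if }\lambda=\e^{-2\pi/\alpha},\\
-2\pi\iu\kappa\big(\bar b+O(\alpha^{1/4}|b|)\big)&\text{if }\lambda=\e^{-4\pi/\alpha}.
\end{cases}
\end{equation}

\emph{Step 4: a zero of the output.} Fix a small $\alpha$. By \eqref{eq:quadratic} and \eqref{eq:ends}, for all sufficiently small $\delta>0$ the closed curve $F\mapsto v_{\lambda,F}(0)$, $|F|=\delta$, has winding number $1$ about the origin at one endpoint of $I_\alpha$, and $-1$ at the other. By homotopy invariance there are $\lambda\in I_\alpha$ and $F$ with $|F|=\delta$ and $v_{\lambda,F}(0)=0$.

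By Lemma~\ref{lem:open}(i), $v=v_{\lambda,F}$ solves \eqref{eq:closed}. By (ii), $\|v\|_\infty+\|\nabla v\|_2\le C\e^{2\pi/\alpha}\delta$, which is at most $\varepsilon$ for small $\delta$. If $v$ vanished identically, then (iii) at $x=0$ would give $\delta\log(1/\lambda)\le C\delta$. This is false for small $\alpha$.
\end{proof}

\begin{remark}
Step~4 is Krasnosel'ski\u\i's bifurcation argument \cite{Kras} in two dimensions. For $\kappa=0$, the determinant of the map $b\mapsto y_*(0)$ in \eqref{eq:ode} is $4\sin^2(\tau/2)$. It vanishes at $\tau=2\pi$ without changing sign, so the errors in \eqref{eq:output} can remove the zero. This is consistent with the stability of the pure vortex \cite{Mae}. The strain produces a change of sign which survives these errors because $\alpha\ll\kappa\ll1$.
\end{remark}

\section{A steady flow with resonant far field}\label{sec:flow}

We now show that the profile in \eqref{eq:profile} is realized by an exact solution without force. The construction uses the fact that a vortex improves the decay of the non-radial modes, which Hillairet and Wittwer \cite{HW} exploited for strong vortices. Related flows near a weak vortex are constructed in \cite{MT}, and exact spiral solutions in \cite{GW}. We need a strain which is much larger than $\alpha^2$, and therefore give a direct proof.

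\begin{theorem}\label{thm:flow}
For every small $\alpha>0$ there is a smooth solution $(U,P)$ of
\begin{equation}\label{eq:free}
-\Delta U+(U\cdot\nabla)U+\nabla P=0,\qquad\Div U=0
\end{equation}
in $\{|x|>1\}$ such that $U=\nabla^\perp\psi$ with single-valued $\psi$, $|U|\le C\alpha/r$, and
\begin{equation}\label{eq:Uprofile}
\big|rU-\alpha\ee_\theta-2\alpha^{7/4}\cos\big(2\theta-\tfrac\alpha2\log r\big)\ee_r\big|\le C\alpha^2\qquad\text{for }1<r\le\e^{4\pi/\alpha}.
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: the equation.} Let $s=\log r$, $D=\partial_s^2+\partial_\theta^2$ and $\psi=\alpha s+\varphi(s,\theta)$. Then
\begin{equation}\label{eq:Upolar}
rU=(\alpha+\varphi_s)\ee_\theta-\varphi_\theta\ee_r,
\end{equation}
and the vorticity is $\e^{-2s}D\varphi$. With $\mathcal L=\big((\partial_s-2)^2+\partial_\theta^2-\alpha\partial_\theta\big)D$, the vorticity equation becomes
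\begin{equation}\label{eq:phi}
\begin{aligned}
\mathcal L\varphi&=\varphi_s\,\partial_\theta D\varphi-\varphi_\theta\,(\partial_s-2)D\varphi\\
&=(\partial_s-1)\partial_\theta(\varphi_s^2-\varphi_\theta^2)+\big(\partial_\theta^2-\partial_s(\partial_s-2)\big)(\varphi_s\varphi_\theta).
\end{aligned}
\end{equation}
Let $\beta+\iu\gamma=\sqrt{4+2\iu\alpha}-2$, so that
\[
\beta=\alpha^2/16+O(\alpha^4),\qquad\gamma=\alpha/2+O(\alpha^3).
\]
The function $z=\e^{2\iu\theta-(\beta+\iu\gamma)s}$ satisfies $\mathcal Lz=0$. On the monomial $z^j\bar z^k$, the derivatives $\partial_s$ and $\partial_\theta$ act as multiplication by $-\zeta$ and $\iu m$, where
\[
m=2(j-k),\qquad\zeta=(j+k)\beta+\iu m\gamma/2 .
\]
Hence $\mathcal L$ acts as multiplication by
\[
\ell=(\zeta^2-m^2)\big((\zeta+2)^2-m^2-\iu\alpha m\big).
\]
Put $n=|\zeta|+|m|$. We work in the space of series $\varphi=\sum_{j+k\ge1}\varphi_{jk}z^j\bar z^k$, with $j,k\ge0$ and $\varphi_{kj}=\overline{\varphi_{jk}}$, for which $\|\varphi\|=\sum n|\varphi_{jk}|$ is finite. This norm is the sum of the $\ell^1$-norms of the coefficients of $\varphi_s$ and $\varphi_\theta$.

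\emph{Step 2: small divisors.} We claim that for $j+k\ge2$
\begin{equation}\label{eq:divisors}
\frac{n\big(|m||\zeta+1|+m^2+|\zeta||\zeta+2|\big)}{|\ell|}\le
\begin{cases}C\alpha^{-2}&\text{if }|m|=2,\\C\alpha^{-1}&\text{otherwise.}\end{cases}
\end{equation}
For $m=0$ the left-hand side equals $1/(\zeta+2)\le\frac12$. By conjugation it remains to consider $m\ge2$, and then the numerator is at most $Cn^3$. Let $\mu_m=\sqrt{m^2+\iu\alpha m}$, so that $\mu_m=m+\iu\alpha/2+O(\alpha^2)$ uniformly in $m$. We factor
\[
\ell=(\zeta+m)(\zeta+2+\mu_m)\,d_1d_2,\qquad d_1=\zeta-m,\quad d_2=\zeta+2-\mu_m.
\]
The first two factors have modulus at least $n/2$. Since $d_2-d_1=2+O(\alpha)$, we have $\max|d_i|\ge\frac12$. So it suffices to bound $\min|d_i|$ from below.

If $\real\zeta\ge2m$, then $\real d_i\ge\frac12\real\zeta\ge cn$. Otherwise $n\le4m$ and $|d_1|\ge m\gamma/2\ge c\alpha n$. In this case, for $m\ge4$,
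\[
|d_2|\ge m\gamma/2-\alpha/2-C\alpha^2\ge c\alpha n,
\]
and for $m=2$ we have $d_2=(j+k-1)\beta\ge c\alpha^2n$. This proves \eqref{eq:divisors}.

\emph{Step 3: closing the loop.} Let $N$ be the symmetric bilinear map obtained by polarizing the last line of \eqref{eq:phi} and dividing each coefficient by $\ell$. Only monomials with $j+k\ge2$ occur in it. Let $\Pi$ be the projection onto the monomials with $|m|=2$, and let $\Pi'=I-\Pi$. A product of two such monomials has $m\in\{0,\pm4\}$. Thus \eqref{eq:divisors} gives
\begin{align*}
\|\Pi N(\varphi,\tilde\varphi)\|&\le C\alpha^{-2}\big(\|\varphi\|\|\Pi'\tilde\varphi\|+\|\Pi'\varphi\|\|\tilde\varphi\|\big),\\
\|\Pi'N(\varphi,\tilde\varphi)\|&\le C\alpha^{-1}\|\varphi\|\|\tilde\varphi\|.
\end{align*}
With respect to the norm $\|\Pi\varphi\|+\alpha^{-1/2}\|\Pi'\varphi\|$, the map $N$ is therefore bounded by $C\alpha^{-3/2}$. We apply Lemma~\ref{lem:loop} in this norm, with $\Lambda=0$ and with the datum $\varphi^0=-\alpha^{7/4}\imag z$. For small $\alpha$ we obtain a solution of $\varphi=\varphi^0+N(\varphi,\varphi)$ with
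\[
\|\varphi-\varphi^0\|\le C\alpha^{-3/2}\alpha^{7/2}=C\alpha^2.
\]

On $s\ge s_0>0$ we have $|z|\le\e^{-\beta s_0}<1$. So the series can be differentiated term by term, it solves \eqref{eq:phi}, and each of its derivatives is bounded there. By \eqref{eq:Upolar},
\[
rU=\alpha\ee_\theta+2\alpha^{7/4}\e^{-\beta s}\cos(2\theta-\gamma s)\ee_r+O(\alpha^2),\qquad s>0.
\]
This gives $|U|\le C\alpha/r$. It also gives \eqref{eq:Uprofile}, since $(\beta+|\gamma-\frac\alpha2|)s\le C\alpha$ for $s\le4\pi/\alpha$.

Finally, $\Delta U-(U\cdot\nabla)U$ is curl free and, for fixed $\alpha$, decays like $r^{-3}$. Its circulation around the unit disc thus vanishes, so it is the gradient of a single-valued function $P$.
\end{proof}

We shall use the following standard consequence of the interior estimates for the Stokes system \cite[Section~IV.4]{Galdi}. Let $(u,p)$ be a bounded weak solution of \eqref{eq:free} in the disc of radius $d$ about $x$, with $d\|u\|_\infty\le1$. Then it is smooth, and
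\begin{equation}\label{eq:interior}
d^j|\nabla^ju(x)|+d^{j+1}|\nabla^jp(x)|\le C_j\|u\|_\infty,\qquad j\ge1.
\end{equation}
With $d=|x|/2$, the flow of Theorem~\ref{thm:flow} satisfies
\begin{equation}\label{eq:Uder}
|\nabla^jU(x)|+|x||\nabla^jP(x)|\le C_j\alpha|x|^{-1-j},\qquad|x|\ge2,\ j\ge1.
\end{equation}

\begin{definition}
Smooth data $(a,f)$ are of \emph{type I} if $f=0$ and $a$ has zero flux through every component of $\partial\Omega$. They are of \emph{type II} if $a=0$ and $f$ is supported in $\{R\le|x|\le2R\}$.
\end{definition}

\begin{lemma}\label{lem:data}
Let $u=\nabla^\perp\Psi$, with single-valued $\Psi$, be a weak solution of \eqref{eq:free} in $\{|x|>1\}$ with $\|u\|_\infty\le1$. Fix a smooth function $\chi_0$ which vanishes on $B_R$ and equals $1$ outside $B_{2R}$, and set
\[
u^{\rm I}=u,\qquad u^{\rm II}=\nabla^\perp\big(\chi_0(\Psi-\Psi(R\ee_1))\big).
\]
These fields solve the first three equations of \eqref{eq:NS} with data of type I and II, respectively, and $\|a\|_{C^k}+\|f\|_{C^k}\le C_k\|u\|_\infty$ for all $k$. They coincide with $u$ outside $B_{2R}$. They are bounded by $C\|u\|_\infty$, and so are their gradients in $\Omega$.
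\end{lemma}

\begin{proof}
The flux vanishes because $\Psi$ is single-valued. For $u^{\rm II}$ take the pressure $\chi_0(p-p(R\ee_1))$ and define $f$ by the equation. The estimates follow from \eqref{eq:interior} with $d=1$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The steady problem}

We first apply Theorem~\ref{thm:resonance} to the Oseen operator $L_O$.

\begin{theorem}\label{thm:nonunique}
Fix one of the types I and II. For every sufficiently small $\alpha>0$ there are $\lambda\in[\e^{-4\pi/\alpha},\e^{-2\pi/\alpha}]$ and data $(a,f)$ of this type with
\begin{equation}\label{eq:small}
\|a\|_{C^k(\partial\Omega)}+\|f\|_{C^k(\overline\Omega)}\le C_k\alpha\qquad\text{for all }k\ge0,
\end{equation}
for which \eqref{eq:NS} has two different solutions $u\in C^\infty(\overline\Omega)$. Both satisfy
\[
\|u\|_{\L^\infty(\Omega)}+\|\nabla u\|_{\L^2(\Omega)}\le C\alpha .
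\]
The constants $C$ and $C_k$ depend only on $\Omega$ and $k$.
\end{theorem}

\begin{proof}
\emph{Step 1: a family of solutions.} Let $L=L_O$ and $\lambda\in I_\alpha$, and take $\psi,P$ from Theorem~\ref{thm:flow}. Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$. For $|x|>\lambda$ put
\begin{gather*}
U_\lambda=\nabla^\perp\Big(\chi\,\big(\psi(\cdot/\lambda)-\psi(\ee_1/\lambda)\big)\Big),\qquad
P_\lambda=\lambda^{-2}\chi\,\big(P(\cdot/\lambda)-P(\ee_1/\lambda)\big),\\
g_\lambda=-\Delta U_\lambda+\Div(U_\lambda\otimes U_\lambda)+\nabla P_\lambda,
\end{gather*}
and extend $U_\lambda$ and $g_\lambda$ by zero. Then $g_\lambda$ is supported in $\{1\le|x|\le2\}$, and $|g_\lambda|\le C\alpha$ by \eqref{eq:Uder}. Consequently,
\[
\|U_\lambda\|_{1,3}+\|\ee_1\odot U_\lambda\|_Y+\|E*g_\lambda\|_X+\|\nabla E*g_\lambda\|_2\le C\alpha .
\]
By Lemmas~\ref{lem:loop} and~\ref{lem:plane}, the equation
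\[
w=-E*g_\lambda+\K(\ee_1\odot U_\lambda)+\K(U_\lambda\odot w+w\otimes w)
\]
has a solution $w_\lambda$ with
\begin{equation}\label{eq:w}
\|w_\lambda\|_X+\lambda^{1/2}\|\nabla w_\lambda\|_2\le C\alpha.
\end{equation}
The compactness argument in Step~1 of the proof of Theorem~\ref{thm:resonance} shows that $w_\lambda$ depends continuously on $\lambda$, locally uniformly in $x$.

Since $\Div(\ee_1\odot w_\lambda)=\partial_1w_\lambda$, the field $\ee_1+U_\lambda+w_\lambda$ solves \eqref{eq:free} for $|x|>\lambda$. Hence
\[
u_\lambda(x)=\lambda(\ee_1+U_\lambda+w_\lambda)(\lambda x)
\]
solves \eqref{eq:free} for $|x|>1$. It has a single-valued stream function, because $w_\lambda$ is solenoidal in all of $\R^2$. By \eqref{eq:Uder}, \eqref{eq:w} and $\lambda\le\alpha$, we have $\|u_\lambda\|_\infty+\|\nabla u_\lambda\|_{\L^2(\Omega)}\le C\alpha$. Let $\hat u_\lambda$ be the field of the chosen type from Lemma~\ref{lem:data}. It obeys the same bound, and its data satisfy \eqref{eq:small}.

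\emph{Step 2: a second solution.} Define $W_\lambda(x)=\lambda^{-1}\hat u_\lambda(x/\lambda)-\ee_1$ for $|x|>\lambda$, and $W_\lambda=0$ otherwise. On $B_{2R\lambda}$ we have $|W_\lambda|\le C\alpha/\lambda$. Outside this disc $W_\lambda=U_\lambda+w_\lambda$, and $r|w_\lambda|\le C\alpha r^{1/2}$ for $r<1$. In view of \eqref{eq:Uprofile}, Assumption~\ref{ass} holds with $M$ independent of $\alpha$.

Let $\lambda$ and $v$ be given by Theorem~\ref{thm:resonance} with $\vartheta=1$ and $\varepsilon=1$. By \eqref{eq:closed}, the two different fields
\[
\hat u_\lambda\qquad\text{and}\qquad\hat u_\lambda+\lambda v(\lambda\,\cdot)
\]
are weak solutions of the first three equations of \eqref{eq:NS} with the same $a$ and $f$. Both satisfy the asserted bound. As the data are smooth, both are smooth up to the boundary \cite[Section~X.1]{Galdi}. For either solution $u$, the difference $u-\lambda\ee_1$ lies in $\L^4(\Omega)$, since $X\subset\L^4$. It is uniformly continuous by \eqref{eq:interior}, and hence tends to zero at infinity.
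\end{proof}

\begin{remark}
In Theorem~\ref{thm:nonunique} the speed $\lambda$ is positive but much smaller than $\alpha$, so there is no conflict with \cite{GKR,KR}. The theorem does not decide whether small data give uniqueness when $\lambda=0$.
\end{remark}

\subsection{The evolution problem}

Let $V$ be the space of solenoidal fields in $H_0^1(\Omega)$ and let $H$ be its closure in $\L^2(\Omega)$. Solenoidal test functions are dense in $V$ \cite[Section~III.4]{Galdi}. A perturbation $z$ of a bounded steady flow $u$, with the data kept fixed, evolves according to
\begin{equation}\label{eq:evolution}
\dot z=Az+B(z\otimes z).
\end{equation}
Here $A\colon V\to V'$ and $B\colon\L^2(\Omega)^{2\times2}\to V'$ are given by
\[
\langle Az,\phi\rangle=\int_\Omega(u\odot z-\nabla z):\nabla\phi\d x,\qquad\langle BT,\phi\rangle=\int_\Omega T:\nabla\phi\d x.
\]
Spectral notions refer to the complexification of the part of $A$ in $H$.

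\begin{definition}
The flow $u$ is \emph{nonlinearly unstable} if \eqref{eq:evolution} has a solution $z\in C((-\infty,0];H)\cap\L^2(-\infty,0;V)$ with $z(0)\ne0$ such that $\|z(t)\|_H\to0$ exponentially as $t\to-\infty$.
\end{definition}

In this case the arbitrarily small perturbations $z(-n)$ grow to the fixed state $z(0)$. So $u$ is not Lyapunov stable in $H$, and in particular no local input-to-state stability estimate holds around $u$. That linear instability implies nonlinear instability is a classical principle, see \cite{FPS} and the references therein. The weighted norms of \cite{HJST}, used backwards in time, give a short proof in our setting.

\begin{lemma}\label{lem:nonlinear}
Suppose that $u$ is bounded and tends to zero at infinity, and that $A$ has an eigenvalue with positive real part. Then $u$ is nonlinearly unstable.
\end{lemma}

\begin{proof}
The form of $-A$ satisfies G\aa rding's inequality on $V$. Hence $A$ generates an analytic semigroup on $H$, whose growth bound $\omega_0$ equals the spectral bound and is thus positive. The map $z\mapsto u\odot z$ is compact from $V$ to $\L^2$. For $\real\zeta>0$, the operator $\zeta-A\colon V\to V'$ is therefore a compact perturbation of a coercive one. So all spectral points in the open right half-plane are eigenvalues. Choose one, $\zeta$, with $\mu=\real\zeta>\omega_0/2$, and an eigenfunction $\phi$ with $\real\phi\ne0$.

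Let $Z_\omega$ be the space of continuous functions $z\colon(-\infty,0]\to H$ for which
\[
\|z\|_{Z_\omega}=\|\e^{-\omega t}z\|_{\L^\infty(-\infty,0;H)}+\|\e^{-\omega t}z\|_{\L^2(-\infty,0;V)}
\]
is finite. By the energy estimate, the linear system $\dot z=(A-2\mu)z+BT$ with output $z\in V$ is well-posed. It is exponentially stable, so its well-posedness constants do not depend on the length of the time interval, cf.\ \cite[Section~2]{HJST}. This means that $(\Phi T)(t)=\int_{-\infty}^t\e^{(t-s)A}BT(s)\d s$ satisfies
\[
\|\Phi T\|_{Z_\mu}\le\|\Phi T\|_{Z_{2\mu}}\le k_1\|\e^{-2\mu t}T\|_{\L^2(-\infty,0;\L^2)}
\]
for some $k_1>0$. Ladyzhenskaya's inequality $\|z\|_4^2\le C\|z\|_2\|\nabla z\|_2$ gives
\[
\|\e^{-2\mu t}z\otimes y\|_{\L^2(-\infty,0;\L^2)}\le C\|z\|_{Z_\mu}\|y\|_{Z_\mu}.
\]
By Lemma~\ref{lem:loop}, for small $\delta>0$ the equation $z=\delta\real(\e^{\zeta t}\phi)+\Phi(z\otimes z)$ has a solution in $Z_\mu$. It solves \eqref{eq:evolution}, and $\|z(0)-\delta\real\phi\|_H\le k_2\delta^2$ with $k_2$ independent of $\delta$. Hence $z(0)\neq0$ for small $\delta$.
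\end{proof}

\begin{theorem}\label{thm:unstable}
Fix one of the types I and II. For every sufficiently small $\alpha>0$ there are data of this type satisfying \eqref{eq:small}, and a smooth solution $u$ of \eqref{eq:NS} with zero velocity at infinity, such that
\[
|u(x)|+|x||\nabla u(x)|\le\frac{C\alpha}{|x|}\qquad\text{in }\Omega
\]
and $A$ has a real eigenvalue in $[\e^{-8\pi/\alpha},\e^{-4\pi/\alpha}]$. In particular, $u$ is nonlinearly unstable.
\end{theorem}

\begin{proof}
Let $u$ be obtained from the flow $U$ of Theorem~\ref{thm:flow} by Lemma~\ref{lem:data}, and extend it by zero to $\overline{B_1}$. The estimates follow from these two results and \eqref{eq:Uder}. By \eqref{eq:Uprofile}, the fields $W_\lambda=\lambda^{-1}u(\cdot/\lambda)$, $\lambda\in I_\alpha$, satisfy Assumption~\ref{ass} with $M$ independent of $\alpha$. Here $\lambda$ is only a scaling parameter.

Let $\lambda$ and $v$ be given by Theorem~\ref{thm:resonance} with $L=L_B$ and $\vartheta=0$. Then $\phi=v(\lambda\,\cdot)$ is a nonzero element of $V$, and
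\[
\lambda^2\phi-\Delta\phi+\Div(u\odot\phi)+\nabla q=0\qquad\text{in }\Omega
\]
for some $q$. Thus $A\phi=\lambda^2\phi$, and Lemma~\ref{lem:nonlinear} applies.
\end{proof}

\begin{remark}
The same proof applies to the family $U_\lambda$ from the proof of Theorem~\ref{thm:nonunique}. It yields an unstable steady flow, driven by a smooth compactly supported force, which is bounded by $C\alpha/|x|$ and vanishes for $|x|\ge2\e^{4\pi/\alpha}$. Let $h\ge0$ be locally bounded with $h(r)=o(\log r)$ as $r\to\infty$. Then $\sup|x|h(|x|)|u(x)|\to0$ along these flows as $\alpha\to0$. So the logarithm in the energy criterion for stability cannot be replaced by any such $h$.
\end{remark}

\subsection{The rotating disc with injection}

Our last example is explicit and does not depend on Sections~\ref{sec:feedback} and~\ref{sec:flow}, except through Lemma~\ref{lem:nonlinear}. Let $\Omega=\{|x|>1\}$. For $\alpha,\sigma\in\R$, Hamel's flow
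\begin{equation}\label{eq:hamel}
u=\frac\alpha r\ee_\theta+\frac\sigma r\ee_r
\end{equation}
solves \eqref{eq:free}. Higaki \cite{Hig23} proved that the semigroup generated by $A$ is bounded on $H$ if $\alpha\neq0$ and $\sigma\le0$ are small, and asked whether this persists for $\sigma>0$. The characterization of eigenvalues by a Bessel integral, which we use below, is taken from \cite{Hig23,Mae}.

\begin{theorem}\label{thm:injection}
Let $\alpha>0$ be sufficiently small and $\sigma=\alpha^2/4$. Then the linearization $A$ at \eqref{eq:hamel} has an eigenvalue with positive real part, and the flow is nonlinearly unstable.
\end{theorem}

\begin{proof}
Let $\xi=\sqrt{1+\iu\alpha+\sigma^2/4}$ and $\eta=\xi-1-\sigma/2$. Our choice of $\sigma$ cancels the quadratic term in $\eta$, so that
\[
\eta=\iu\alpha/2+O(\alpha^3),\qquad 2\pi\iu/\eta=4\pi/\alpha+O(\alpha).
\]
For $|\arg k|<\pi/4$ put $\omega(r)=r^{\sigma/2}K_\xi(kr)$. This function decays exponentially, and Bessel's equation gives $(k^2-\Delta+u\cdot\nabla)(\omega\e^{\iu\theta})=0$. Define
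\[
\Psi(r)=\frac12\int_1^r\Big(r-\frac{t^2}r\Big)\omega(t)\d t,\qquad\phi=\nabla^\perp(\Psi\e^{\iu\theta}).
\]
Then $\phi$ vanishes on $\partial\Omega$ and has vorticity $\omega\e^{\iu\theta}$. Since $u$ is irrotational, $k^2\phi-\Delta\phi+\Div(u\odot\phi)$ is curl free. Its circulation vanishes because of the factor $\e^{\iu\theta}$, so it is a gradient. If $\int_1^\infty\omega\d r=0$, then $\phi$ and $\nabla\phi$ decay at least like $r^{-2}$. In that case $\phi\in V$ and $A\phi=k^2\phi$ with $\real k^2>0$. It thus suffices to find a zero of
\[
I(k)=k^{1+\sigma/2}\int_1^\infty\omega\d r=\int_k^\infty t^{-1-\eta}\,t^\xi K_\xi(t)\d t
\]
in the sector $|\arg k|<\pi/4$.

We have $(t^\xi K_\xi)'=-t^\xi K_{\xi-1}$, and $|K_{\xi-1}(t)|\le K_{1/4}(\real t)$ for $|\xi-1|\le\frac14$. Hence, for $|t|\le1$ in the sector,
\[
t^\xi K_\xi(t)=c_\alpha+O(|t|^{3/2}),\qquad c_\alpha=2^{\xi-1}\Gamma(\xi),
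\]
where $\Gamma$ now denotes the Gamma function. It follows that
\[
I(k)=c_\alpha\frac{k^{-\eta}-1}\eta+d_\alpha+O(|k|),\qquad|k|\le1,
\]
with
\[
d_\alpha=\int_0^\infty t^{-1-\eta}\big(t^\xi K_\xi(t)-c_\alpha\one_{(0,1)}(t)\big)\d t .
\]
As $\alpha\to0$ we have $c_\alpha\to1$, and $d_\alpha\to d_0\in\R$ by dominated convergence. Substitute $k=\exp(w-2\pi\iu/\eta)$ with $|w-d_0|\le\frac12$. Then $|\arg k|\le\frac12+O(\alpha)<\pi/4$, $k\to0$ and $k^{-\eta}=\e^{-\eta w}$. Therefore $I(k)\to d_0-w$ uniformly in $w$. By Rouch\'e's theorem, $I$ has a zero in the sector for all small $\alpha$. Lemma~\ref{lem:nonlinear} completes the proof.
\end{proof}

\begin{remark}
Stability results which treat the radial part of \eqref{eq:hamel} as a perturbation of the rotating flow, such as \cite{MaeRem}, must therefore restrict the injection in terms of the rotation. Smallness of $|\alpha|+|\sigma|$ alone is not sufficient.
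\end{remark}

\end{document}
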